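\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bl}{\bm{\ell}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title[General hypersurfaces of bidegree $(2,d)$]{Manin's conjecture for general hypersurfaces of bidegree $(2,d)$ with fibres of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture for a general hypersurface of bidegree $(2,d)$ in $\PP^{m-1}\times\PP^{n-1}$, where $d\geq 2$ and $n$ is large in terms of $m$ and $d$. The only restriction on $m$ is the Fano condition $m\geq 3$. Thus the result covers conic bundles, and also quadric surface bundles, from which a thin set is removed. It follows from an asymptotic formula that holds in boxes of every shape. The main step is to show that, on average over quadratic forms, the normalised number of zeros becomes independent of the height while the height is still small enough for the geometry of numbers to evaluate it.
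\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The circle method counts the zeros of a bihomogeneous form when both groups of variables are large. Schindler~\cite{Sch14} adapted Birch's work~\cite{Birch} to this setting and obtained an asymptotic formula for the number of zeros $(\x,\y)$ with $\x$ of size $P_1$ and $\y$ of size $P_2$. Hochfilzer~\cite{Hoch} lowered the number of variables for systems of bidegree $(1,1)$ and $(2,1)$, using ideas of Rydin Myerson~\cite{RM}. For one smooth form of bidegree $(2,1)$ his theorem needs more than $25$ variables in $\x$.

In both papers the required number of variables tends to infinity as $\log P_1/\log P_2$ tends to $0$ or $\infty$. Hochfilzer explains that this cannot be avoided unless certain vectors $\x$ and $\y$ are left out of the count, and he raises the problem of working with such a count.

In this paper we treat general forms of bidegree $(2,d)$ in boxes of every shape, with as few as three variables in $\x$. Let $m\geq3$ and $d\geq 2$, and consider
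\[
F(\x,\y)=\sum_{1\leq i\leq j\leq m}g_{ij}(\y)x_ix_j ,
\]
where the $g_{ij}\in\Z[y_1,\dots,y_n]$ are forms of degree $d$. There are $R=m(m+1)/2$ of them, and we write $\bm g$ for the system they form. Let $V^*\subset\mathbb{A}^n$ be its Birch singular locus, on which the Jacobian matrix of $\bm g$ has rank less than $R$. We assume throughout that
\begin{equation}\label{eq.hyp}
n-\dim V^*>R(R+1)(d-1)2^{d-1}.
\end{equation}
A diagonal system whose $R\times R$ minors are all non-zero has $\dim V^*=R-1$. Hence, by semicontinuity, \eqref{eq.hyp} holds on a dense Zariski open set of forms $F$ as soon as
\begin{equation}\label{eq.n}
n\geq R(R+1)(d-1)2^{d-1}+R.
\end{equation}

We call an integral quadratic form in $m$ variables \emph{admissible} if its determinant is non-zero and, when $m=4$, is not a square. Writing $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the maximum norm, we put
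\[
N(P_1,P_2)=\#\left\{(\x,\y)\in\Z^m\times\Z^n:\
\begin{array}{l}\x\text{ primitive},\ |\x|\leq P_1,\ \|\y\|\leq P_2,\\
F(\x,\y)=0,\ F(\cdot,\y)\text{ admissible}\end{array}\right\}.
\]
The associated local densities are
\begin{align*}
\sigma_\infty&=\lim_{\eta\to0}(2\eta)^{-1}\operatorname{vol}\{(\x,\y):|\x|\leq1,\ \|\y\|\leq1,\ |F(\x,\y)|\leq\eta\},\\
\sigma_p&=\lim_{k\to\infty}p^{-k(m+n-1)}\#\{(\x,\y)\bmod p^k:\ p\nmid\x,\ F(\x,\y)\equiv0\bmod p^k\}.
\end{align*}

\begin{theorem}\label{thm.boxes}
Let $m\geq3$ and $d\geq 2$, and assume \eqref{eq.hyp}. Then the product $\sigma=\sigma_\infty\prod_p\sigma_p$ converges absolutely, and there is $\delta>0$ such that
\[
N(P_1,P_2)=\sigma P_1^{m-2}P_2^{n-d}+O\left(P_1^{m-2}P_2^{n-d}\min\{P_1,P_2\}^{-\delta}\right)
\]
for all $P_1,P_2\geq1$. The implied constant and $\delta$ depend only on $F$.
\end{theorem}

\subsection{Manin's conjecture}
Let $V\subset\PP^{m-1}_\Q\times\PP^{n-1}_\Q$ be the hypersurface $F=0$. For general $F$ it is smooth, by Bertini's theorem. Its anticanonical bundle is $\mathcal O(m-2,n-d)$, so for $n>d$ it is Fano exactly when $m\geq3$. An anticanonical height is given on primitive integer representatives by
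\[
H(\x,\y)=|\x|^{m-2}\|\y\|^{n-d}.
\]
Let $\Omega\subset V(\Q)$ consist of the points at which $F(\cdot,\y)$ is not admissible.

\begin{theorem}\label{thm.manin}
Let $m\geq3$ and $d\geq2$. Assume \eqref{eq.hyp}, and assume that $V$ is smooth. Then $\Omega$ is thin and
\[
\#\{z\in V(\Q)\setminus\Omega:H(z)\leq B\}=cB\log B+O(B\log\log B)
\]
as $B\to\infty$, where $c=\sigma/(4\zeta(n-d))$ is the constant predicted by Peyre~\cite{Peyre}. In particular, the Manin--Peyre conjecture holds for a general Fano hypersurface of bidegree $(2,d)$ whenever $n$ satisfies \eqref{eq.n}.
\end{theorem}

For $m\neq4$ we remove only the singular fibres of $V\to\PP^{n-1}$. For $m=3$ this morphism is a conic bundle whose discriminant has degree $3d$. For $m=4$, a smooth fibre with square determinant and a rational point is isomorphic to $\PP^1\times\PP^1$. Each such fibre contains $\gg B\log B$ points of height at most $B$, which is why these fibres are removed.

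Schindler~\cite{Sch16} proved the conjecture for smooth biprojective hypersurfaces when both $m$ and $n$ are exponentially large in the total degree. Browning and Hu~\cite{BHu} treated biquadratic hypersurfaces with $m=n>35$. The closest results with fibres of small dimension concern the case $d=1$. Le Boudec~\cite{LB} found the order of magnitude for the diagonal hypersurface in $\PP^2\times\PP^2$. Browning and Heath-Brown~\cite{BHB20} proved the conjecture for the diagonal hypersurface in $\PP^3\times\PP^3$, with a thin set of the same kind as $\Omega$. Bonolis, Browning and Huang~\cite{BBH} proved it for a family of quadric surface bundles over $\PP^1$.

Our range for $m$ is best possible, but the theorems have two limitations. Condition \eqref{eq.hyp} does not hold for every smooth $V$ of large dimension. Also, $n$ grows exponentially with $d$, because we apply Birch's theorem to $\bm g$. We have not tried to lower $n$. For $d=2$ the methods of Rydin Myerson~\cite{RM} and of Kim and Yeon~\cite{KY} would be relevant to this.

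\subsection*{Conventions}
The letters $\varepsilon$ and $\delta$ denote an arbitrarily small and a sufficiently small positive number, respectively. Their values may change between occurrences. Implied constants may depend on $m$ and $\varepsilon$, and in Section~\ref{sec.proofs} also on $F$. We write $e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$. A star on a sum over residues, or vectors of residues, modulo $q$ restricts it to those coprime to $q$.

\section{Averages over quadratic forms}
We identify an integral quadratic form $a(\x)=\sum_{i\leq j}a_{ij}x_ix_j$ with its coefficient vector $a\in\Z^R$, and we write $M_a$ for its Hessian matrix. Let $N_a(X)$ be the number of primitive $\x\in\Z^m$ with $a(\x)=0$ and $|\x|\leq X$. Given $A\geq2$, define
\[
\av{f(a)}=A^{1-R}\sum_{\substack{|a|\leq A\\ a\text{ admissible}}}f(a),\qquad X_0=A^{m-11/10}.
\]
With this normalisation $\av{1}\ll A$, and the expected order of $\av{N_a(X)}$ is $X^{m-2}$. The theorems above rest on the following result.

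\begin{theorem}\label{thm.stable}
Let $m\geq3$. For all $A\geq2$ and $X\geq X_0$ we have
\[
\av{\left|\frac{N_a(X)}{X^{m-2}}-\frac{N_a(X_0)}{X_0^{m-2}}\right|}\ll A^{-\delta}.
\]
\end{theorem}

Up to height $X_0$ we can fix $\x$ and count the forms vanishing at $\x$ as points of a lattice. This is familiar from work on random hypersurfaces, for instance that of Browning, Le Boudec and Sawin~\cite{BLS}. Theorem~\ref{thm.stable} then carries the resulting formula to all larger heights. Browning and Heath-Brown~\cite{BHB20} also divide their count between the two projections. In our setting the two ranges overlap, so we never have to average the singular series of the fibres.

We prove Theorem~\ref{thm.stable} for $m=3,4$ in Section~\ref{sec.small}. For $m=4$ we cut the quadric into conics. Such slicing has been used to obtain upper bounds~\cite{HB02,BHB18}. Here we use \emph{all} planes up to a suitable height, so that the number of planes through a point is known asymptotically, and this yields an asymptotic formula. For $m\geq5$ we use the circle method in Section~\ref{sec.circle}. Theorems~\ref{thm.boxes} and~\ref{thm.manin} are deduced in Section~\ref{sec.proofs}.

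\section{Preliminaries from the geometry of numbers}
Let $\Lambda$ be a lattice of rank $k$ with successive minima $\lambda_1\leq\dots\leq\lambda_k$. Then $\lambda_1\cdots\lambda_k\asymp\det\Lambda$. The lattice has a \emph{reduced basis}, whose vectors have lengths $\asymp\lambda_i$ and in which any vector $\bu$ has coordinates $O(|\bu|/\lambda_i)$. Therefore
\begin{equation}\label{eq.upper}
\#\{\bu\in\Lambda:|\bu|\leq T\}\ll\frac{T^k}{\det\Lambda}\prod_{i}\max\{1,\lambda_i/T\}.
\end{equation}
Suppose instead that the minima are taken with respect to a symmetric convex body $K$, and that $\mathcal R\subset K$ is semi-algebraic of bounded complexity. Davenport's lemma~\cite{Dav}, applied in a reduced basis, gives
\begin{equation}\label{eq.dav}
\#(\Lambda\cap\mathcal R)=\frac{\operatorname{vol}\mathcal R}{\det\Lambda}+O\Bigg(\sum_{j=0}^{k-1}\frac1{\lambda_1\cdots\lambda_j}\Bigg).
\end{equation}
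The \emph{height} of a subspace $W\subset\Q^m$ is $\det(W\cap\Z^m)$, and it equals the height of $W^\perp$. By a theorem of Schmidt~\cite{Schmidt}, there are $O(h^m)$ subspaces of height at most $h$.

\subsection{Forms vanishing at a point}
For primitive $\x\in\Z^m$ the vector $\bm v(\x)=(x_ix_j)_{i\leq j}$ is primitive. So the lattice
\[
\Lambda_{\x}=\{a\in\Z^R:a(\x)=0\}
\]
has rank $R-1$ and determinant $|\bm v(\x)|\asymp|\x|^2$. Let $\lambda_1(\x),\dots,\lambda_{m-1}(\x)$ be the minima of $\{\bl\in\Z^m:\bl\cdot\x=0\}$, a lattice of determinant $|\x|$. Put $L=A^{1-1/(20m)}$. We say that $\x$ is \emph{good} if $\lambda_{m-1}(\x)\leq L$, and \emph{bad} otherwise.

\begin{lemma}\label{lem.lattice}
\begin{enumerate}
\item[(i)] If $\x$ is good, then all minima of $\Lambda_{\x}$ are $O(L)$. There are $O(A^{R-1}|\x|^{-2})$ forms $a\in\Lambda_{\x}$ with $|a|\leq A$, and $O(A^{R-1-\delta}|\x|^{-2})$ of them are not admissible.
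\item[(ii)] For $1\leq Z\leq2X_0$ we have
\[
\sum_{\substack{|\x|\leq Z\\ \x\text{ bad}}}\#\{a\in\Lambda_{\x}:|a|\leq A\}\ll Z^{m-2}A^{R-1-\delta}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $A$ is large. Choose independent vectors $\bl_i$ attaining the minima $\lambda_i=\lambda_i(\x)$, and regard them as linear forms. Adjoining $\bl_i$ to the ideal $(\bl_1,\dots,\bl_{i-1})$ increases the dimension of its quadratic part by $m+1-i$. Multiplying the $\bl_i$ by suitable coordinates, we therefore find $R-1$ independent vectors in $\Lambda_{\x}$, of which $m+1-i$ have length $O(\lambda_i)$ for each $i$. By \eqref{eq.upper},
\begin{equation}\label{eq.count}
\#\{a\in\Lambda_{\x}:|a|\leq A\}\ll\frac{A^{R-1}}{|\x|^2}\prod_{i=1}^{m-1}\max\{1,\lambda_i/A\}^{m+1-i}.
\end{equation}
This proves the first two assertions of (i).

For the third, use coordinates in a reduced basis of $\Lambda_{\x}$. The ball $|a|\leq A$ is then covered by cubes of side $A/L$ and of total volume $O(A^{R-1}|\x|^{-2})$. A unimodular substitution identifies $\Lambda_{\x}$ with $\{a_{11}=0\}$ and preserves $\det M_a$. Hence $\det M_a$ is a non-zero polynomial on $\Lambda_{\x}$, and it vanishes on a proportion $O(L/A)$ of each cube.

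If $m=4$, then on $\{a_{11}=0\}$ the determinant is linear in $a_{44}$, with a coefficient that is a non-zero polynomial modulo every odd prime $p$. So it is a quadratic non-residue on a proportion $1/2+O(1/p)$ of $\Lambda_{\x}/p\Lambda_{\x}$. By the large sieve~\cite[Chapter 12]{Serre}, it is a square on a proportion $O((L/A)^{1/2}\log A)$ of each cube. This proves (i).

For (ii) it suffices to treat $Z/2<|\x|\leq Z$. Note that $Z\ll A^{-1/20}L^{m-1}$, whence $\lambda_1\leq L$. Thus a bad vector has $\lambda_j\leq L<\lambda_{j+1}$ for some $1\leq j\leq m-2$. Consider the vectors with a given $j$ for which $\prod_{i>j}(\lambda_i/L)$ lies in $[D,2D)$. For these, \eqref{eq.count} is $O(A^{R-1}Z^{-2}D^{m-1})$.

Each such $\x$ lies in the subspace annihilated by $\bl_1,\dots,\bl_j$. This has dimension $m-j$ and height
\[
h\leq\lambda_1\cdots\lambda_j\ll h_0:=ZD^{-1}L^{-(m-1-j)}.
\]
The minima of its integer lattice are $O(h)$, hence $O(Z)$, so it contains $O(Z^{m-j}/h)$ vectors of length at most $Z$. Summing over subspaces, we find that the number of $\x$ in question is
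\[
\ll h_0^{m-1}Z^{m-j}=Z^mD^{1-m}(Z/L^{m-1})^{m-1-j}\ll Z^mD^{1-m}A^{-1/20}.
\]
There are $O(\log A)$ dyadic values of $D$, and (ii) follows.
\end{proof}

Summing over $\x$ gives the following bounds.

\begin{corollary}\label{cor.upper}
For $Z\leq2X_0$ and $0<\theta\leq1/2$ we have
\[
\av{N_a(Z)}\ll Z^{m-2},\qquad \av{N_a((1+\theta)X_0)-N_a((1-\theta)X_0)}\ll(\theta+A^{-\delta})X_0^{m-2}.
\]
\end{corollary}

\subsection{Points on a conic}
Heath-Brown~\cite{HB23} showed that the asymptotic formula for a conic is governed by its smallest zero. We prove a version of this that is uniform in the ambient lattice. We shall not need the value of the leading constant.

\begin{lemma}\label{lem.conic}
Let $T\geq2$, let $W\subset\Q^m$ be a three-dimensional subspace of height at most $T$, and put $\Lambda=W\cap\Z^m$. Let $a$ be an integral quadratic form with $|a|\leq T$ that is non-degenerate on $W$. Let $\omega$ be the least length of a non-trivial zero of $a$ in $\Lambda$, with $\omega=\infty$ if there is none. Then there is a constant $c=c(a,W)$ such that, for all $Z>0$,
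\[
\#\{\x\in\Lambda\text{ primitive}:a(\x)=0,\ |\x|\leq Z\}=cZ+O\big(T^\varepsilon(1+Z)^\varepsilon(Z/\omega)^{1/2}\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\omega<\infty$. By Cassels' theorem~\cite{Cassels} we then have $\omega\leq T^{O(1)}$. Projection from a smallest zero parametrises the conic by a map $\phi\colon\Q^2\to W$. In a reduced basis of $\Lambda$, its components are three linearly independent integral binary quadratic forms with coefficients of size $T^{O(1)}$. Let $D$ be the absolute value of the determinant of their coefficient matrix.

Every non-trivial zero in $W$ is of the form $\pm\phi(\bu)/k$ with $k$ a square-free positive integer and $\bu\in\Q^2$. The sign and $k$ are unique, and $\bu$ is unique up to sign. For $p\nmid D$ we have $|\phi(\bu)|_p=|\bu|_p^2$, so the zero is primitive at $p$ exactly when $p\nmid k$ and $|\bu|_p=1$. By M\"obius inversion, the number we want is
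\begin{equation}\label{eq.moebius}
\sum_{k,l\mid D}\mu^2(k)\mu(l)\sum_{(f,D)=1}\mu(f)\,U_{\phi/(kl)}\Big(\frac{Z}{lf^2}\Big),
\end{equation}
where
\[
U_\psi(t)=\#\{\bu\in\Q^2\setminus\{\bm0\}:\psi(\bu)\in\Lambda,\ |\psi(\bu)|\leq t\}.
\]
We claim that for each $\psi=\phi/(kl)$ there is a constant $c_\psi\ll T^\varepsilon/\omega$ such that
\begin{equation}\label{eq.claim}
U_\psi(t)=c_\psi t+O\big(T^\varepsilon(t/\omega)^{1/2}\big)\qquad(t>0).
\end{equation}
This implies the lemma. Indeed, apply \eqref{eq.claim} to the terms of \eqref{eq.moebius} with $f\leq Z^{1/2}$. The other terms vanish, and completing the sum of main terms costs $O(T^\varepsilon Z^{1/2}/\omega)$.

To prove the claim, we first decompose $\mathcal S=\{\bu\in\Q^2:\psi(\bu)\in\Lambda\}$ into lattices. At $p\nmid D$ the condition is $\bu\in\Z_p^2$. If $p^\nu\,\|\,D$ with $\nu\geq1$, the condition is $|\psi_i(\bu)|_p\leq1$ for the three components $\psi_i$, and it forces $\bu\in p^{-\nu}\Z_p^2$.

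If $\psi_i$ is anisotropic over $\Q_p$, then $|\psi_i|_p^{1/2}$ is an ultrametric norm, so the inequality for $\psi_i$ defines a lattice. Otherwise $\psi_i=\xi\xi'$ for linear forms with coefficients in $\Z_p$ and $p^{-2}\Z_p$, respectively. Inside $p^{-\nu}\Z_p^2$ the inequality then defines the union of the lattices
\[
\Gamma_j=\{\bu\in p^{-\nu}\Z_p^2:|\xi(\bu)|_p\leq p^j,\ |\xi'(\bu)|_p\leq p^{-j}\},\qquad-\nu-2\leq j\leq\nu.
\]
For a given $\bu$, the indices $j$ with $\bu\in\Gamma_j$ form an interval. So the indicator function of the union is $\sum\bm1_{\Gamma_j}-\sum\bm1_{\Gamma_j\cap\Gamma_{j+1}}$, which has $4\nu+5$ terms. Multiplying over $i$ and $p$, we express $\bm1_{\mathcal S}$ as a signed sum of the indicator functions of at most $\prod_{p\mid D}(4\nu+5)^3\ll T^\varepsilon$ lattices $\Gamma\subset\mathcal S$.

Next consider $\mathcal R=\{\bu\in\R^2:|\psi(\bu)|\leq1\}$. Let $\chi_1,\chi_2,\chi_3$ be the components of $\psi$ in an orthonormal basis. If $\chi_i$ is definite, then $|\chi_i|\leq1$ defines an ellipse. Otherwise write $\chi_i=\xi\xi'$ with real linear forms that are bounded by $2^J$ on $\mathcal R$, where $J\ll\log T$. Divide $\mathcal R$ according to the least integer $j\geq-J$ with $|\xi|\leq2^j$. The corresponding piece lies in the convex set given by $|\xi|\leq2^j$ and $|\xi'|\leq2^{1-j}$.

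Doing this for each $i$, we partition $\mathcal R$ into $O(T^\varepsilon)$ semi-algebraic sets $\mathcal R'$ of bounded complexity. Each lies in a symmetric convex body $K$ on which $|\psi|\leq4$.

A non-zero $\bu\in\Gamma$ has $|\psi(\bu)|\geq\omega$. Hence the first minimum of $\Gamma$ with respect to $t^{1/2}K$ is at least $(\omega/4t)^{1/2}$. Minkowski's theorem gives $\operatorname{vol}K/\det\Gamma\ll1/\omega$, and \eqref{eq.dav} gives
\[
\#(\Gamma\cap t^{1/2}\mathcal R')=t\operatorname{vol}\mathcal R'/\det\Gamma+O\big(1+(t/\omega)^{1/2}\big).
\]
Summing over $\Gamma$ and $\mathcal R'$ proves \eqref{eq.claim} for $t\geq\omega$, together with the bound for $c_\psi$. For $t<\omega$ we have $U_\psi(t)=0$, and \eqref{eq.claim} follows from that bound.
\end{proof}

\section{Forms in three and four variables}\label{sec.small}

\begin{proof}[Proof of Theorem~\ref{thm.stable} for $m=3$]
Let $\omega_a$ be the least length of a non-trivial integer zero of $a$. For $t\leq A$, Corollary~\ref{cor.upper} gives $\av{\bm1_{\omega_a\leq t}}\leq\av{N_a(t)}\ll t$. Since $\av1\ll A$, a dyadic decomposition yields $\langle\omega_a^{-1/2}\rangle\ll A^{1/2}$. By Lemma~\ref{lem.conic} there are constants $c_a$ such that
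\[
\av{|N_a(Z)/Z-c_a|}\ll Z^\varepsilon(A/Z)^{1/2}\ll A^{-\delta}
\]
for all $Z\geq X_0=A^{19/10}$. Now take $Z=X$ and $Z=X_0$.
\end{proof}

For the rest of this section let $m=4$. An admissible form has no totally isotropic rational subspace of dimension two, since it would otherwise be hyperbolic and have square determinant. Put
\[
\beta(X)=1+\sup_{1\leq Z\leq X}Z^{-2}\av{N_a(Z)}.
\]

\begin{proposition}\label{prop.step}
For $X\geq X_0$ and $X^{0.995}\leq Z\leq X$ we have
\[
\av{\left|\frac{N_a(X)}{X^2}-\frac{N_a(Z)}{Z^2}\right|}\ll\beta(X)X^{-0.005}.
\]
\end{proposition}
\begin{proof}
Write $\beta=\beta(X)$ and $Y=X^{3/5}$. Since $X_0=A^{29/10}$, we have $A\leq X^{0.345}$. For admissible $a$, let $\mathcal L_a$ be the set of $\bl\in\Z^4$ with $0<|\bl|\leq Y$ such that $a$ is non-degenerate on $\bl^\perp$. For $0<t\leq X$ we count in two ways the number $W_a(t)$ of pairs $(\x,\bl)$ such that $\x$ is a primitive zero of $a$ with $|\x|\leq t$, and $\bl\in\mathcal L_a$ satisfies $\bl\cdot\x=0$.

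First fix $\x$. Suppose that $\bl\neq\bm 0$ satisfies $\bl\cdot\x=0$ and that $a$ is degenerate on $\bl^\perp$. The radical of $\bl^\perp$ spans a totally isotropic subspace together with $\x$, so the radical must be $\Q\x$. Thus $\bl$ is proportional to $M_a\x$, which leaves $O(Y)$ possibilities. By \eqref{eq.dav}, the number of $\bl\in\mathcal L_a$ orthogonal to $\x$ is therefore
\[
\frac{4\pi Y^3}{3|\x|}+O\Big(\frac{Y^2}{h(\x)}+Y\Big),\qquad\text{where }h(\x)=\lambda_1(\x)\lambda_2(\x).
\]
The vector $\x$ lies in a two-dimensional subspace of height at most $h(\x)$, and each such subspace contains at most four primitive zeros. So only $O(h^4)$ primitive zeros have $h(\x)\leq h$. It follows that the sum of $1/h(\x)$ over any $k$ of them is $O(k^{3/4})$. Writing $S_a(t)$ for the sum of $1/|\x|$ over the primitive zeros with $|\x|\leq t$, we obtain
\begin{equation}\label{eq.W1}
Y^{-3}W_a(t)=\tfrac{4\pi}{3}S_a(t)+O\big(Y^{-1}N_a(t)^{3/4}+Y^{-2}N_a(t)\big).
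\end{equation}
By H\"older's inequality,
\begin{equation}\label{eq.E1}
\av{Y^{-1}N_a(t)^{3/4}+Y^{-2}N_a(t)}\ll\beta t\Big(\frac{A^{1/4}X^{1/2}}{Y}+\frac{X}{Y^2}\Big)\ll\beta tX^{-0.01}.
\end{equation}
Partial summation gives $\av{S_a(t)}\ll\beta t$, and hence
\begin{equation}\label{eq.Wupper}
\av{W_a(t)}\ll\beta Y^3t\qquad(0<t\leq X).
\end{equation}

Now fix $\bl\in\mathcal L_a$ instead, and let $\omega_{a,\bl}$ be the least length of a non-trivial integer zero of $a$ in $\bl^\perp$. By Lemma~\ref{lem.conic},
\begin{equation}\label{eq.W2}
W_a(t)=C_at+O\Big(X^{1/2+\varepsilon}\sum_{\bl\in\mathcal L_a}\omega_{a,\bl}^{-1/2}\Big),
\end{equation}
where $C_a$ does not depend on $t$. At most $W_a(s)$ vectors $\bl$ have $\omega_{a,\bl}\leq s$. We apply \eqref{eq.Wupper} for dyadic $s\leq AY\leq X^{0.945}$, and bound the terms with $\omega_{a,\bl}>AY$ trivially. This gives
\begin{equation}\label{eq.E2}
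\Big\langle\sum_{\bl\in\mathcal L_a}\omega_{a,\bl}^{-1/2}\Big\rangle\ll\beta Y^3(AY)^{1/2}+AY^4(AY)^{-1/2}\ll\beta Y^3X^{0.48}.
\end{equation}

Compare \eqref{eq.W1} with \eqref{eq.W2}. In view of \eqref{eq.E1} and \eqref{eq.E2}, there are numbers $c_a$ and $E_a$, independent of $t$, such that
\[
|S_a(t)-c_at|\leq E_a\quad(0<t\leq X),\qquad\av{E_a}\ll\beta X^{0.99}.
\]
Finally,
\[
N_a(t)=tS_a(t)-\int_0^tS_a(s)\,ds=\tfrac12c_at^2+O(tE_a).
\]
Taking $t=Z$ and $t=X$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.stable} for $m=4$]
We first show that $\beta$ is bounded. For $X\geq X_0$, Proposition~\ref{prop.step} gives
\[
\beta(X)\leq\beta(X^{0.995})+O(\beta(X)X^{-0.005}).
\]
Let $C$ be a large absolute constant. For $X\geq\max\{X_0,C\}$ we deduce that
\[
\beta(X)\leq\big(1+O(X^{-0.005})\big)\beta(X^{0.995}).
\]
Also $\beta(\max\{X_0,C\})\ll1$. This follows from Corollary~\ref{cor.upper} if $X_0\geq C$, and it is trivial otherwise because $A$ is then bounded. Iterating, we get $\beta(X)\ll1$ for all $X$, uniformly in $A$.

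Now apply Proposition~\ref{prop.step} repeatedly, replacing $X$ by $\max\{X^{0.995},X_0\}$ until $X_0$ is reached. The errors add up to $O(X_0^{-0.005})$.
\end{proof}

\section{The circle method}\label{sec.circle}
In this section $m\geq5$. We need an asymptotic formula with explicit dependence on the form, in the spirit of Browning and Dietmann~\cite{BD}. For odd $m$ we use Kloosterman's refinement, arranged as in~\cite{HB83}.

Let $a$ be admissible with $|a|\leq A$. Put $\Delta=|\det M_a|\ll A^m$, and let $r=r(a)$ be the largest invariant factor of $M_a$. Then $r$ and $\Delta$ have the same prime divisors. The Smith normal form shows that
\begin{equation}\label{eq.kernel}
K_q:=\#\{\x\bmod q:M_a\x\equiv\bm0\bmod q\}\leq(q,r)\Delta/r.
\end{equation}
Let $0<\theta\leq1/2$. Let $w\colon\R^m\to[0,1]$ be a smooth function supported in $|\x|\leq2$ whose derivatives of order $k$ are $O_k(\theta^{-k})$. Below, $C$ denotes a constant depending only on $m$.

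\begin{proposition}\label{prop.circle}
There is a real number $c_w(a)$ such that, for all $X\geq1$,
\[
\sum_{\substack{\x\text{ primitive}\\a(\x)=0}}w(\x/X)=c_w(a)X^{m-2}+O(\mathcal E_a(X)),
\]
where
\[
\mathcal E_a(X)=\theta^{-C}r^{-1/2}Q^\varepsilon\big(Q^{m/2}+A^{m/2}Q^{\lfloor m/2\rfloor}\big),\qquad Q=\lceil XA^{1/2}\rceil.
\]
\end{proposition}
\begin{proof}
It suffices to prove such a formula for the sum over all integer zeros, for $X\geq1/2$. To see this, note that $\mathcal E_a\gg1$, so the case $X=1$ shows that the leading constant is $O(\mathcal E_a(1))$. Also $\mathcal E_a(X/k)\ll k^{-2}\mathcal E_a(X)$ for $k\leq2X$. M\"obius inversion then gives the result for primitive zeros.

In the rest of the proof, $\lesssim$ allows a factor $O(\theta^{-C}Q^\varepsilon)$. Put $S(\alpha)=\sum_{\x}w(\x/X)e(\alpha a(\x))$. The Farey dissection of order $Q$ gives
\begin{equation}\label{eq.farey}
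\int_0^1S(\alpha)\,d\alpha=\sum_{q\leq Q}\int_{|z|\leq1/(qQ)}\sum_{b\in\mathcal B(q,z)}S(b/q+z)\,dz.
\end{equation}
Here $\mathcal B(q,z)$ consists of the reduced residues $b$ whose inverse $\bar b$ lies in a certain interval modulo $q$. It contains all reduced residues when $|z|\leq1/(2qQ)$. By Poisson summation,
\[
S(b/q+z)=q^{-m}\sum_{\bm c\in\Z^m}G_q(b,\bm c)I(z,\bm c/q),
\]
where
\[
G_q(b,\bm c)=\sum_{\x\bmod q}e_q(ba(\x)+\bm c\cdot\x),\qquad I(z,\bm\xi)=\int w(\x/X)e(za(\x)-\bm\xi\cdot\x)\,d\x .
\]

\emph{The complete sums.} Let $T_q(u,\bm c)=\sum_{b\bmod q}^*e_q(u\bar b)G_q(b,\bm c)$. Squaring gives $|G_q(b,\bm c)|^2\leq q^mK_q$, so
\begin{equation}\label{eq.T}
|T_q(u,\bm c)|\leq q^{1+m/2}K_q^{1/2}.
\end{equation}
Suppose that $m$ is odd and $p\nmid2\Delta$. Then $G_p(b,\bm c)=\gamma\,(\frac bp)\,e_p(t\bar b)$, where $|\gamma|=p^{m/2}$ and neither $\gamma$ nor $t$ depends on $b$. Hence $|T_p(u,\bm c)|\leq p^{(m+1)/2}$. By the Chinese remainder theorem we may then divide the right side of \eqref{eq.T} by $q_1^{1/2}$, where $q_1$ is the product of the primes $p\nmid2\Delta$ that divide $q$ exactly once.

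Write $q=q_1q_2q_3$, where $q_2$ is composed of primes dividing $2\Delta$, and $q_3$ is square-full and coprime to $2\Delta$. There are $O(Q^\varepsilon)$ values of $q_2\leq Q$, and $(q,r)\leq q_2$. Therefore
\[
\sum_{q\leq Q}(q,r)^{1/2}q_1^{-1/2}\ll\sum_{q_2,q_3\leq Q}(Q/q_3)^{1/2}\ll Q^{1/2+\varepsilon}.
\]
For even $m$ we use $\sum_{q\leq Q}(q,r)^{1/2}\ll Q^{1+\varepsilon}$ instead. In both cases \eqref{eq.kernel} yields
\begin{equation}\label{eq.Tsum}
Q^{m/2-1}\sum_{q\leq Q}q^{-1-m/2}\max_{u,\bm c}|T_q(u,\bm c)|\lesssim(\Delta/r)^{1/2}Q^{\lfloor m/2\rfloor}.
\end{equation}

\emph{The integrals.} Fourier inversion of $w$ and the formula for a Gaussian integral give
\begin{equation}\label{eq.I}
I(z,\bm\xi)\ll\theta^{-C}\min\{X^m,|z|^{-m/2}\Delta^{-1/2}\}.
\end{equation}
By repeated integration by parts, the vectors with $|\bm c|\gg\theta^{-1}Q^\varepsilon q(X^{-1}+|z|AX)$ make a negligible contribution. Let $q\leq Q$ and $|z|\leq1/(qQ)$, so that $|z|AX^2\leq Q/q$. Since $\Delta\ll A^m$, we get
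\begin{align*}
\sum_{\bm c\neq\bm0}|I(z,\bm c/q)|&\lesssim q^m(X^{-1}+|z|AX)^m\min\{X^m,|z|^{-m/2}\Delta^{-1/2}\}\\
&\ll q^m(1+|z|AX^2)^{m/2}A^{m/2}\Delta^{-1/2}\ll(qQA)^{m/2}\Delta^{-1/2}.
\end{align*}
By \eqref{eq.I}, the last bound also holds for $I(z,\bm0)$ when $|z|>1/(2qQ)$.

\emph{The main term.} Completion bounds the sum of $G_q(b,\bm c)$ over $b\in\mathcal B(q,z)$ by $O(\log(2q)\max_u|T_q(u,\bm c)|)$. By \eqref{eq.Tsum}, the terms of \eqref{eq.farey} with $\bm c\neq\bm0$ or $|z|>1/(2qQ)$ therefore contribute $\lesssim r^{-1/2}A^{m/2}Q^{\lfloor m/2\rfloor}$. What remains is
\[
\sum_{q\leq Q}q^{-m}T_q(0,\bm0)\int_{|z|\leq1/(2qQ)}I(z,\bm0)\,dz.
\]
By \eqref{eq.T} and \eqref{eq.I}, extending the integrals to $\R$ costs
\[
\lesssim\sum_{q\leq Q}q^{1-m/2}K_q^{1/2}(qQ)^{m/2-1}\Delta^{-1/2}\lesssim r^{-1/2}Q^{m/2}.
\]
Moreover, \eqref{eq.I} gives $\int_\R|I(z,\bm0)|\,dz\lesssim X^{m-2}\Delta^{-1/m}$. Extending the sum to all $q$ thus costs
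\[
\lesssim X^{m-2}\Delta^{1/2-1/m}r^{-1/2}\sum_{q>Q}q^{1-m/2}(q,r)^{1/2}\lesssim r^{-1/2}Q^{m/2},
\]
because $X^{m-2}\Delta^{1/2-1/m}\ll Q^{m-2}$. The completed expression is $X^{m-2}$ times a real number independent of $X$.
\end{proof}

\begin{lemma}\label{lem.level}
We have $\langle r(a)^{-1/2}\rangle\ll A^{1/10+\varepsilon}$.
\end{lemma}
\begin{proof}
Let $k\neq0$. The polynomial $\det M_a-k$ is linear in $a_{11}$. The coefficient of $a_{11}$ is a form of positive degree, so it has no factor in common with the remaining part, which is non-zero at the origin. Hence $\det M_a-k$ is absolutely irreducible.

By Pila's theorem~\cite{Pila}, an absolutely irreducible polynomial of degree $m$ in $R$ variables has $O(A^{R-2+1/m+\varepsilon})$ integer zeros of size at most $A$, uniformly in its coefficients. Each value of $r$ allows only $O(A^\varepsilon)$ values of $\det M_a$, since $r$ determines the prime divisors of $\Delta$. So $\av{\bm1_{r(a)\leq t}}\ll tA^{-4/5+\varepsilon}$. Use this for dyadic $t\leq A^{9/5}$, and use $\av1\ll A$ for the remaining forms.
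\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.stable} for $m\geq5$]
Let $Z\geq X_0$. By Lemma~\ref{lem.level},
\[
Z^{2-m}\av{\mathcal E_a(Z)}\ll\theta^{-C}Z^\varepsilon\times
\begin{cases}A^{27/20}Z^{-1/2}+A^{18/5}Z^{-1}&\text{if }m=5,\\ A^{3m/4+1/10}Z^{2-m/2}&\text{if }m\geq6.\end{cases}
\]
We have $X_0=A^{39/10}$ for $m=5$, and $3m/4+1/10<(m/2-2)(m-11/10)$ for $m\geq6$. So the right side is $O(\theta^{-C}A^{-\delta})$. Taking $\theta=A^{-\eta}/2$ with a small fixed $\eta>0$, we make it $O(A^{-\delta})$.

Choose weights $w_\pm$ as above with
\[
\bm1_{|\x|\leq1-\theta}\leq w_-\leq\bm1_{|\x|\leq1}\leq w_+\leq\bm1_{|\x|\leq1+\theta}.
\]
By Proposition~\ref{prop.circle}, both $N_a(X)/X^{m-2}$ and $N_a(X_0)/X_0^{m-2}$ lie between $c_{w_-}(a)$ and $c_{w_+}(a)$, up to errors of average size $O(A^{-\delta})$. The same proposition at height $X_0$, together with Corollary~\ref{cor.upper}, gives
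\[
\av{|c_{w_+}(a)-c_{w_-}(a)|}\ll\theta+A^{-\delta}.
\]
The theorem follows.
\end{proof}

\section{Proofs of Theorem~\ref{thm.boxes} and Theorem~\ref{thm.manin}}\label{sec.proofs}
Let $\rho(a)$ be the number of $\y\in\Z^n$ with $\|\y\|\leq P_2$ and $\bm g(\y)=a$. Put $A=C_FP_2^d$, where $C_F\geq2$ is so large that $\rho(a)=0$ for $|a|>A$. Then
\begin{equation}\label{eq.N}
N(P_1,P_2)=\sum_{a\text{ admissible}}\rho(a)N_a(P_1).
\end{equation}

We recall Birch's theorem~\cite[Theorem 1 and \S5]{Birch}. Define
\[
S_{\bm b,q}=q^{-n}\sum_{\y\bmod q}e_q(\bm b\cdot\bm g(\y)),\qquad S_\infty(\bm\gamma)=\int_{[-1,1]^n}e(\bm\gamma\cdot\bm g(\y))\,d\y.
\]
Under \eqref{eq.hyp} there is $\kappa>R+1$ such that $S_{\bm b,q}\ll q^{-\kappa}$ for $(\bm b,q)=1$, and $S_\infty(\bm\gamma)\ll(1+|\bm\gamma|)^{-\kappa}$. Moreover, uniformly in $a\in\Z^R$,
\begin{equation}\label{eq.birch}
\rho(a)=P_2^{n-dR}\big(\mathfrak S(a)\mathfrak I(a/P_2^d)+O(P_2^{-\delta})\big),
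\end{equation}
where
\[
\mathfrak S(a)=\sum_{q\geq1}\ \sideset{}{^*}\sum_{\bm b\bmod q}S_{\bm b,q}\,e_q(-\bm b\cdot a),\qquad\mathfrak I(\bm t)=\int_{\R^R}S_\infty(\bm\gamma)e(-\bm\gamma\cdot\bm t)\,d\bm\gamma.
\]
In particular $\rho(a)\ll P_2^{n-dR}$. The function $\mathfrak I$ is the density of the image under $\bm g$ of Lebesgue measure on $[-1,1]^n$. It has compact support, and it is Lipschitz continuous because $\kappa>R+1$.

\subsection{Counting on the fibres over $\x$}
For primitive $\x$, with $\bm v=\bm v(\x)$, put
\[
s_q(\x)=\sideset{}{^*}\sum_{t\bmod q}S_{t\bm v,q},\qquad\mathfrak S_{\x}=\sum_{q\geq1}s_q(\x),\qquad\mathfrak I_{\x}=\frac1{|\bm v|}\int_{\bm v^\perp}\mathfrak I(\bm t)\,d\bm t.
\]
The last two quantities are the singular series and the singular integral of the single form $F(\x,\cdot)$. The definition of $\mathfrak I_{\x}$ makes sense for all real $\x\neq\bm0$. It gives a function that is homogeneous of degree $-2$ and Lipschitz on the unit sphere.

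\begin{lemma}\label{lem.small}
For $P_1\leq X_0$ we have
\[
N(P_1,P_2)=P_2^{n-d}\sum_{\substack{|\x|\leq P_1\\\x\text{ primitive}}}\mathfrak S_{\x}\mathfrak I_{\x}+O(P_1^{m-2}P_2^{n-d-\delta}).
\]
\end{lemma}
\begin{proof}
Let $\x$ be good and let $q\leq A/L$. By Lemma~\ref{lem.lattice}(i), the lattice $q\Lambda_{\x}$ has a fundamental cell of diameter $O(qL)$. Comparing the sum over each of its cosets with an integral, we obtain
\[
\sum_{a\in\Lambda_{\x}}e_q(-\bm b\cdot a)\mathfrak I(a/P_2^d)=P_2^{d(R-1)}\Big(\tau\,\mathfrak I_{\x}+O\Big(\frac{qL}{A|\x|^2}\Big)\Big).
\]
Here $\tau=1$ if the character $e_q(\bm b\cdot a)$ is trivial on $\Lambda_{\x}$, and $\tau=0$ otherwise. As $\bm v$ is primitive, $\tau=1$ exactly when $\bm b\equiv t\bm v\bmod q$ for some $t$, and then $(\bm b,q)=(t,q)$.

Multiply by $S_{\bm b,q}$ and sum over $\bm b$ and $q\leq A/L$, noting that $\sum q^{R+1-\kappa}$ over this range is $O((A/L)^{1-\delta})$. The terms with $q>A/L$ contribute $O(A^{-\delta})$ to $\mathfrak S(a)$ and to $\mathfrak S_{\x}$. So \eqref{eq.birch} and Lemma~\ref{lem.lattice}(i) give
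\[
\sum_{\substack{a\in\Lambda_{\x}\\a\text{ admissible}}}\rho(a)=P_2^{n-d}\big(\mathfrak S_{\x}\mathfrak I_{\x}+O(A^{-\delta}|\x|^{-2})\big).
\]

By Lemma~\ref{lem.lattice}(ii), the bad vectors contribute $O(P_1^{m-2}P_2^{n-d-\delta})$ to $N(P_1,P_2)$. The proof of that lemma also shows that $O(Z^mA^{-\delta})$ bad vectors have $Z/2<|\x|\leq Z$. Since $\mathfrak S_{\x}\mathfrak I_{\x}\ll|\x|^{-2}$, they may be included in the main term.
\end{proof}

\begin{lemma}\label{lem.constant}
The product $\sigma$ converges absolutely, and for $Z\geq1$ we have
\[
\sum_{\substack{|\x|\leq Z\\\x\text{ primitive}}}\mathfrak S_{\x}\mathfrak I_{\x}=\sigma Z^{m-2}+O(Z^{m-3}\log2Z).
\]
\end{lemma}
\begin{proof}
The values of $F(\x,\cdot)$ on $[-1,1]^n$ have a continuous density, which is $O(|\x|^{-2})$ and equals $\mathfrak I_{\x}$ at zero. Since $m\geq3$, dominated convergence gives $\sigma_\infty=\int_{|\x|\leq1}\mathfrak I_{\x}\,d\x$.

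Let $(\x_0,q)=1$. We claim that, uniformly in $q$,
\begin{equation}\label{eq.class}
\sum_{\substack{|\x|\leq Z,\ \x\text{ primitive}\\\x\equiv\x_0\bmod q}}\mathfrak I_{\x}=\frac{\sigma_\infty Z^{m-2}}{q^m}\prod_{p\nmid q}(1-p^{-m})+O(Z^{m-3}\log2Z).
\end{equation}
Work in a shell $t/2<|\x|\leq t$ with $t\geq1$. M\"obius inversion leads to sums over translates of $kq\Z^m$, where $k\leq t$ is coprime to $q$. Replacing such a sum by an integral costs $O(t^{-2}(t/k)^{m-1})$. Summing over $k$ and completing the main term costs $O(t^{m-3})$ in total. This proves \eqref{eq.class}.

The function $s_q(\x)$ is periodic modulo $q$, and it is $O(q^{1-\kappa})$ when $(\x,q)=1$. Since $\kappa>R+1\geq m+4$, we may multiply \eqref{eq.class} by $s_q(\x_0)$ and sum over $\x_0$ and $q$. The coefficient of $\sigma_\infty Z^{m-2}$ is an absolutely convergent Euler product, whose factor at $p$ is
\[
1-p^{-m}+\sum_{k\geq1}p^{-km}\sideset{}{^*}\sum_{\x\bmod p^k}s_{p^k}(\x).
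\]
By orthogonality, $\sum_{j=0}^ks_{p^j}(\x)$ is $p^{k(1-n)}$ times the number of zeros of $F(\x,\cdot)$ modulo $p^k$. So this factor is $\sigma_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.boxes}]
For $P_1\leq X_0$, combine Lemmas~\ref{lem.small} and~\ref{lem.constant}. For $P_1>X_0$, we use \eqref{eq.N}, the bound $\rho(a)\ll P_2^{n-dR}$ and Theorem~\ref{thm.stable} to get
\[
\frac{N(P_1,P_2)}{P_1^{m-2}}-\frac{N(X_0,P_2)}{X_0^{m-2}}\ll P_2^{n-dR}A^{R-1-\delta}\ll P_2^{n-d-\delta}.
\]
Since $X_0\geq P_2$, the result follows from the case $P_1=X_0$.
\end{proof}

\subsection{Points of bounded height}
\begin{proof}[Proof of Theorem~\ref{thm.manin}]
The map $\bm g$ is a submersion outside $V^*$, which has codimension at least two. As $\det M_a$ is irreducible, the form $\det M_{\bm g(\y)}$ is therefore non-zero and square-free. Its zeros define a proper closed subset of $V$. The generic fibre of $V\to\PP^{n-1}$ is a smooth quadric, so it is geometrically integral. When $m=4$, adjoining a square root of this determinant thus gives an irreducible double cover of $V$. Hence $\Omega$ is thin.

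Let $\Phi(s,t)$ count the points of $V(\Q)\setminus\Omega$ with $|\x|^{m-2}\leq s$ and $\|\y\|^{n-d}\leq t$. Each point has four primitive representatives, and admissibility is unchanged when $\y$ is scaled. So Theorem~\ref{thm.boxes} and M\"obius inversion in $\y$ give
\[
\Phi(s,t)=cst+O(st\min\{s,t\}^{-\delta})\qquad(s,t\geq1).
\]

Put $T=(\log B)^{2/\delta}$. By a dyadic decomposition, the points of height at most $B$ with $|\x|^{m-2}\leq T$ or $|\x|^{m-2}>B/T$ number $O(B\log T)$. Divide $(T,B/T]$ into $O((\log B)^2)$ intervals $(s,s']$ with $s'/s=1+O(1/\log B)$. The number of points of height at most $B$ with $|\x|^{m-2}\in(s,s']$ lies between the values of $\Phi(s',t)-\Phi(s,t)$ at $t=B/s'$ and $t=B/s$. It is therefore
\[
cB\log(s'/s)+O(B(\log B)^{-2}).
\]
Summing over the intervals proves the asymptotic formula.

It remains to compare $c$ with Peyre's constant. This is the usual computation for biprojective hypersurfaces; compare~\cite{Sch16}. By the Lefschetz theorems, the geometric Picard group of $V$ is freely generated by the two hyperplane classes, and $\operatorname{Br}V=\operatorname{Br}\Q$. These classes span the effective cone, since both projections have fibres of positive dimension. Hence Peyre's constant is
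\[
\frac{\tau_\infty}{(m-2)(n-d)}\prod_p(1-p^{-1})^2\tau_p,
\]
where $\tau_v$ is the local Tamagawa volume of $V(\Q_v)$.

The densities $\sigma_v$ are volumes for the Leray measure on the affine cone $F=0$. The loci $\x=\bm0$ and $\y=\bm0$ contribute nothing to them, because $m>2$ and $n>d$. Integrating out the two scalings gives
\[
\tau_\infty=\tfrac14(m-2)(n-d)\sigma_\infty,\qquad(1-p^{-1})^2\tau_p=(1-p^{-(n-d)})\sigma_p.
\]
So Peyre's constant equals $\sigma/(4\zeta(n-d))=c$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.
\bibitem{BBH} D. Bonolis, T. Browning and Z. Huang, \emph{Density of rational points on some quadric bundle threefolds}, Math. Ann. \textbf{390} (2024).
\bibitem{BD} T. D. Browning and R. Dietmann, \emph{On the representation of integers by quadratic forms}, Proc. London Math. Soc. \textbf{96} (2008).
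\bibitem{BHB18} T. D. Browning and D. R. Heath-Brown, \emph{Counting rational points on quadric surfaces}, Discrete Anal. (2018).
\bibitem{BHB20} T. D. Browning and D. R. Heath-Brown, \emph{Density of rational points on a quadric bundle in $\PP^3\times\PP^3$}, Duke Math. J. \textbf{169} (2020).
\bibitem{BHu} T. D. Browning and L. Q. Hu, \emph{Counting rational points on biquadratic hypersurfaces}, Adv. Math. \textbf{349} (2019).
\bibitem{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. \textbf{197} (2023).
\bibitem{Cassels} J. W. S. Cassels, \emph{Bounds for the least solutions of homogeneous quadratic equations}, Proc. Cambridge Philos. Soc. \textbf{51} (1955).
\bibitem{Dav} H. Davenport, \emph{On a principle of Lipschitz}, J. London Math. Soc. \textbf{26} (1951); corrigendum, \textbf{39} (1964).
\bibitem{HB83} D. R. Heath-Brown, \emph{Cubic forms in ten variables}, Proc. London Math. Soc. \textbf{47} (1983).
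\bibitem{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002).
\bibitem{HB23} D. R. Heath-Brown, \emph{The distribution of rational points on conics}, Acta Arith. \textbf{209} (2023).
\bibitem{Hoch} L. Hochfilzer, \emph{Systems of bihomogeneous forms of small bidegree}, arXiv:2305.16159.
\bibitem{KY} W. Kim and K. Yeon, \emph{On systems of quadratic forms in many variables}, arXiv:2611.40098.
\bibitem{LB} P. Le Boudec, \emph{Density of rational points on a certain smooth bihomogeneous threefold}, Int. Math. Res. Not. (2015).
\bibitem{Peyre} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995).
\bibitem{Pila} J. Pila, \emph{Density of integral and rational points on varieties}, Ast\'erisque \textbf{228} (1995).
\bibitem{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018).
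\bibitem{Sch14} D. Schindler, \emph{Bihomogeneous forms in many variables}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014).
\bibitem{Sch16} D. Schindler, \emph{Manin's conjecture for certain biprojective hypersurfaces}, J. Reine Angew. Math. \textbf{714} (2016).
\bibitem{Schmidt} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968).
\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.
\end{thebibliography}
\end{document}
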